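\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\rA}{\mathrm{A}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[The dimension conjecture for ball algebras]{Duality, localization and the dimension conjecture for ball algebras}
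\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the ball algebras $\rA(\bB_d)$, $d\ge1$, are pairwise non-isomorphic as Banach spaces. More generally, if $D\subset\bC^m$ and $D'\subset\bC^n$ are strictly pseudoconvex domains and $\rA(D)$ is isomorphic to a complemented subspace of $\rA(D')$, then $m\le n$. The proof represents operators by measures on the boundary, and compares the rate at which analytic functions can be localized with a Hardy inequality on the Heisenberg group.
\end{abstract}

\subjclass[2020]{46J15, 46B03, 32A38, 46E15}
\keywords{Ball algebra, dimension conjecture, peak points, Henkin measures, Drury--Arveson space}
\maketitle

\section{Introduction}\label{S:intro}

By a theorem of Milutin, the Banach spaces $\rC(K)$ are all isomorphic as $K$ ranges over the uncountable compact metric spaces. Their linear structure keeps no record of the dimension of $K$. Analytic functions are more rigid. The F.~and M.~Riesz theorem splits the dual of the disc algebra into an absolutely continuous and a singular summand, and much of the Banach space theory of that algebra grows out of this splitting \cite{Pel}.

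For the algebra $\rA(\bB_d)$ of the unit ball in $\bC^d$, the corresponding splitting is
\[
\rA(\bB_d)^*\simeq H^\infty(\bB_d)_*\oplus_1\operatorname{TS},
\]
where the first summand comes from the Henkin measures and $\operatorname{TS}$ consists of the totally singular ones \cite[Chapter 9]{Rudin}. Clou\^atre and Davidson \cite{CD} found a decomposition of the same shape for the closure $\A_d$ of the polynomial multipliers of the Drury--Arveson space, and used it for peak interpolation; see \cite{Hartz,DH,CH} for later developments. Henkin introduced the measures behind all of this work with a specific question in mind. Write $\rA(D)$ for the algebra of continuous functions on $\ol D$ that are holomorphic on the domain $D$. How much of $D$ is determined by the Banach space $\rA(D)$? The expectation that the number of variables is determined is known as the \emph{dimension conjecture} \cite{Pel,GK}.

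Henkin \cite{Henkin} proved that a polydisc algebra $\rA(\bD^n)$ with $n\ge2$ is not isomorphic to any ball algebra. Mityagin and Pe\l czy\'nski \cite{MP} separated the disc algebra from $\rA(\bB_d)$ and $\rA(\bD^d)$ for $d\ge2$, and Bourgain \cite{Bdim} settled the conjecture for polydiscs. The case of balls is recorded as open in \cite{GK}, and to our knowledge it has remained open even for $\rA(\bB_2)$ and $\rA(\bB_3)$. The decomposition of the dual has the same form in every dimension. Moreover, the analogous statement for Hardy spaces is false, since $H^p(\bB_d)$ is isomorphic to $H^p(\bD)$ for $1\le p<\infty$ \cite{Woj}.

We prove the dimension conjecture for balls, and for all smoothly bounded strictly pseudoconvex domains. In particular,
\[
\rA(\bB_m)\text{ is isomorphic to a complemented subspace of }\rA(\bB_n)
\iff m\le n .
\]

Two features of the duality theory drive the argument. First, every boundary point is a peak point. Thus an operator represented by a kernel of measures has a well defined diagonal part, a device borrowed from Kalton's work on $L^p$ \cite{Kalton}. Second, multiplication by a smooth function preserves $\rA(D)$ up to a compact error. This goes back to Henkin, and was developed by Cole and Gamelin \cite{CG} and by Bourgain \cite{BDP}. What is new here is that the \emph{rate} of this compactness obstructs isomorphisms. The exponent is suggested by the Janson--Wolff cut-off for Hankel operators \cite{JW,AFJP}, although we do not use that result.

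The paper is organized as follows.

Section \ref{S:prelim} collects the known results that we use.

In Section \ref{S:local} we show that in $\bC^n$, imposing $N$ linear conditions on an analytic function allows it to be cut off with an error of roughly $N^{-1/2n}$ (Theorem \ref{T:local}).

Section \ref{S:codim} shows that $N$ linear conditions on $\rA(D)$ are felt only near $N$ points of the boundary (Proposition \ref{P:pierce}).

In Section \ref{S:hardy} we prove a Hardy inequality for the complement of $N$ points. For $D\subset\bC^m$, it implies that a positive measure cannot be nearly constant away from $N$ points with an error much below $N^{-1/(2m-1)}$ (Theorem \ref{T:rigid}).

These estimates are incompatible when $2n<2m-1$. In Section \ref{S:main} we deduce the main result, Corollary \ref{C:main}: if $D\subset\bC^m$ is strictly pseudoconvex and $m\geq2$, then $\rA(D)$ is not isomorphic to a complemented subspace of
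\begin{enumerate}[label=\normalfont{(\roman*)}]
\item $\rA(D')$, for any strictly pseudoconvex $D'\subset\bC^n$ with $n<m$, or
\item $\mathrm{R}(K)$ or $\rA(K)$, for any compact $K\subset\bC$.
\end{enumerate}
We end by using the duality theorem of \cite{CD} to separate $\A_d$ from the ball algebras.

\section{Preliminaries}\label{S:prelim}

Strictly pseudoconvex domains are assumed to be bounded and to have $\rC^\infty$ boundary. The letters $C$ and $c$ denote positive constants that may change from line to line, and $a\asymp b$ means $ca\le b\le Ca$.

\subsection{Strictly pseudoconvex domains}
Let $D\subset\bC^d$ be strictly pseudoconvex with $d\ge2$. We regard $\rA(D)$ as a subspace of $\rC(\partial D)$. The functions holomorphic near $\ol D$ are dense in it \cite[Chapter VII]{Range}. Let $\sigma$ be normalized surface measure and $\mathbf n$ the outer unit normal.

Vectors in the complex tangent spaces of $\partial D$ are called \emph{horizontal}. They form a contact structure. Let $\varrho(y,z)$ be the infimum of the lengths of horizontal curves from $y$ to $z$, and let $B_\varrho(y,r)$ be the associated balls. The ball-box theorem \cite{NSW} gives
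\begin{equation}\label{e:box}
\varrho(y,z)^2\asymp|y-z|^2+|\ip{y-z,\mathbf n(y)}|,
\qquad \sigma(B_\varrho(y,r))\asymp r^{2d}
\end{equation}
for $r$ at most the diameter.

The following is the integral formula of Henkin and Ram\'irez, with the support function furnished by the embedding theorem of Forn\ae ss; see \cite{Forn} and \cite[Chapter VII]{Range}. For the ball, $\Phi(y,z)=1-\ip{z,y}$ and $\kappa=1$.

\begin{theorem}[Henkin, Ram\'irez, Forn\ae ss]\label{T:HR}
There are smooth functions $\Phi$ and $\kappa$ on $\partial D\times\ol D$, holomorphic in the second variable, such that
\begin{enumerate}[label=\normalfont{(\roman*)}]
\item $\re\Phi(y,z)\ge c|y-z|^2$;
\item $\Phi(y,z)=a(y)\ip{y-z,\mathbf n(y)}+O(|y-z|^2)$ with $a(y)\asymp1$;
\item with $\K=\kappa\Phi^{-d}$, the operator
\[
\mathcal CG(z)=\int_{\partial D}\K(y,z)G(y)\,d\sigma(y),\qquad z\in D,
\]
satisfies $\mathcal CG=G$ for all $G\in\rA(D)$.
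\end{enumerate}
\end{theorem}

On the boundary we have $|\Phi|\asymp\varrho^2$ by \eqref{e:box}. The horizontal derivatives of $\Phi(y,\cdot)$ vanish at $y$, so they are $O(\varrho(y,\cdot))$. It follows that
\begin{equation}\label{e:CZ}
|\K(y,z)|\le \frac{C}{\varrho(y,z)^{2d}},\qquad
|\K(y,z)-\K(y,z')|\le\frac{C\varrho(z,z')}{\varrho(y,z)^{2d+1}},
\end{equation}
the second estimate being valid when $2\varrho(z,z')\le\varrho(y,z)$.

If $b$ is smooth on $\ol D$ and $G\in\rA(D)$, then
\begin{equation}\label{e:comm}
\mathcal C(bG)(z)=b(z)G(z)+\int_{\partial D}(b(y)-b(z))\K(y,z)G(y)\,d\sigma(y).
\end{equation}
The integrand is $O(|\Phi|^{1/2-d})$, which is uniformly integrable for $z\in\ol D$. Hence $\mathcal C(bG)\in\rA(D)$, and \eqref{e:comm} persists on $\partial D$.

Given an integer $M>2d$, we define peak functions
\[
p_{y,r}=\big(1+r^{-2}\Phi(y,\cdot)\big)^{-M}\in\rA(D),\qquad y\in\partial D,\ r>0 .
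\]
They satisfy $p_{y,r}(y)=1=\|p_{y,r}\|$. For $z,z'\in\partial D$ we have
\begin{equation}\label{e:peak}
|p_{y,r}(z)|\asymp\Big(1+\frac{\varrho(y,z)}r\Big)^{-2M},\qquad
|p_{y,r}(z)-p_{y,r}(z')|\le \frac{C\varrho(z,z')}r .
\end{equation}
Constants are allowed to depend on $M$.

\subsection{The Heisenberg group}\label{SS:H}
Let $m\ge2$ and put $Q=2m$. The Heisenberg group is $\bH=\bC^{m-1}\times\bR$ with product and dilations
\[
(z,t)(z',t')=(z+z',\,t+t'+2\operatorname{Im}\ip{z,z'}),\qquad \delta_r(z,t)=(rz,r^2t).
\]
The gauge $|(z,t)|=(|z|^4+t^2)^{1/4}$ gives a left invariant metric $|y^{-1}\zeta|$. The ball $B(y,r)$ for this metric has Lebesgue measure $cr^Q$. Write $z_j=s_j+is_{m-1+j}$. The horizontal left invariant fields are
\[
X_j=\partial_{s_j}+2s_{m-1+j}\partial_t,\qquad X_{m-1+j}=\partial_{s_{m-1+j}}-2s_j\partial_t,\qquad 1\le j<m .
\]
They are divergence free, and $[X_1,X_m]=-4\partial_t$. We put $\nabla u=(X_ku)_k$. The following is the Sobolev inequality on $\bH$ \cite[Chapter IV]{VSC}.

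\begin{theorem}[Pansu, Varopoulos]\label{T:sob}
If $u$ is locally Lipschitz on $\bH$ and both $u$ and $\nabla u$ are integrable, then $\|u\|_{Q/(Q-1)}\le C\|\nabla u\|_1$.
\end{theorem}

Now let $D\subset\bC^m$ be strictly pseudoconvex. By Darboux's theorem and a dilation, we may identify an open subset of $\partial D$ with $B(0,4)\subset\bH$ so that the horizontal vectors correspond. We fix such a chart. On $B(0,3)$ the gauge metric is comparable to $\varrho$.

The chart provides many annihilating measures. Let $\mathcal J$ be the complex structure on horizontal vectors. For real $\psi\in\rC_c^\infty(B(0,2))$ put
\[
\mathcal D_k\psi=\operatorname{div}\big(\psi\,(X_k+i\mathcal JX_k)\big),
\]
where the divergence is taken with respect to Lebesgue measure in the chart. The field $\mathcal JX_k$ is a combination of the $X_l$ with smooth real coefficients, and $\|\psi\|_\infty\le C\|\nabla\psi\|_\infty$. Therefore
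\begin{equation}\label{e:D}
\re\mathcal D_k\psi=X_k\psi,\qquad\|\mathcal D_k\psi\|_\infty\le C\|\nabla\psi\|_\infty .
\end{equation}
The field $X_k+i\mathcal JX_k$ is of type $(0,1)$. If $f,G\in\rA(D)$ and $f$ has no zeros on the support of $\psi$, then
\begin{equation}\label{e:ann}
\int\frac{G}{f}\,\mathcal D_k\psi\,d\zeta=0 .
\end{equation}
Indeed, this is an integration by parts when $f$ and $G$ are holomorphic near $\ol D$, and the general case follows by approximation.

\subsection{Measurable selection}\label{SS:sel}
We need two standard facts \cite[Sections 12.C and 18.C]{Kechris}. A continuous surjection between compact metric spaces has a Borel right inverse. A Borel subset of a product of Polish spaces with countable sections is a countable union of graphs of partially defined Borel maps; this is the Lusin--Novikov theorem.

\section{Localization of analytic functions}\label{S:local}

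In this section we measure how well a space of functions withstands multiplication by a fine partition of unity.

\begin{defn}\label{D:loc}
Let $K$ be a compact metric space and let $\alpha>0$. A closed subspace $Y\subset\rC(K)$ is \emph{$\alpha$-localizable} if there are constants $C_Y$ and $N_0$ with the following property. For each integer $N\ge N_0$ and each $\ep>0$, there are finitely many points $\xi_i\in K$, non-negative functions $\chi_i,h_i\in\rC(K)$, and subspaces $Y_i\subset Y$ of codimension at most $N$ such that
\begin{enumerate}[label=\normalfont{(\roman*)}]
\item $1\le\sum_i\chi_i\le C_Y$ and $\sum_ih_i\le C_Y$;
\item $\sum_i\chi_i(x)\dist(x,\xi_i)\le\ep$ for all $x\in K$;
\item for each $F\in Y_i$ there is $F'\in Y$ with
\[
|\chi_iF-F'|\le N^{-1/\alpha}\|F\|\,h_i\quad\text{on }K .
\]
\end{enumerate}
\end{defn}

\begin{theorem}\label{T:local}
If $D\subset\bC^n$ is strictly pseudoconvex and $n\ge2$, then $\rA(D)$ is $\alpha$-localizable for every $\alpha>2n$.
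\end{theorem}

\begin{proof}
Choose $M>2n$ and $\alpha'$ so that $2n(1+1/M)<\alpha'<\alpha$. Let $r>0$ be small, let $\{\xi_i\}$ be a maximal $r$-separated subset of $(\partial D,\varrho)$, and put $p_i=p_{\xi_i,r}$. By \eqref{e:box} and \eqref{e:peak},
\[
\sum_i|p_i|^4\asymp1,\qquad\sum_i|p_i|^{1/2}\le C,\qquad
\sum_i|p_i(x)|^4\varrho(x,\xi_i)\le Cr .
\]
So (i) and (ii) hold for small $r$ if $\chi_i$ and $h_i$ are suitable fixed multiples of $|p_i|^4$ and $|p_i|^{1/2}$.

Fix $i$, and write $p=p_i$ and $b=\ol p^{\,2}$. For $F\in\rA(D)$ let
\[
e_F(z)=\int_{\partial D}(b(y)-b(z))\K(y,z)p(y)F(y)\,d\sigma(y),\qquad z\in\partial D .
\]
By \eqref{e:comm}, the function $|p|^4F+pe_F=p\,\mathcal C(bpF)$ belongs to $\rA(D)$. It remains to make $pe_F$ small.

Suppose that $\|F\|\le1$. We have $|b(y)-b(z)|\le C\min\{1,\varrho(y,z)/r\}$ and $\int|p|\,d\sigma\le Cr^{2n}$. For $0<\tau\le1$, summing over dyadic annuli gives
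\begin{gather}
\int_{\varrho(y,z)\le\tau r}|b(y)-b(z)|\,|\K(y,z)|\,d\sigma(y)\le C\tau,\label{e:near}\\
\int_{\varrho(y,z)>\tau r}\varrho(y,z)^{-2n}|p(y)|\,d\sigma(y)\le C\log(2/\tau).\label{e:far}
\end{gather}
Taking $\tau=1$ shows that $|e_F|\le C$.

Next let $\tau\le1/4$ and $\varrho(z,z')\le\tau r$. By \eqref{e:near}, the region $\varrho(y,z)\le2\tau r$ contributes at most $C\tau$ to each of $e_F(z)$ and $e_F(z')$. Elsewhere, the difference of the two integrands is $p(y)F(y)$ times
\[
(b(z')-b(z))\K(y,z')+(b(y)-b(z))\big(\K(y,z)-\K(y,z')\big).
\]
This expression is at most $C\tau\varrho(y,z)^{-2n}$ in modulus by \eqref{e:CZ}. Using \eqref{e:far}, we obtain
\[
|e_F(z)-e_F(z')|\le C\tau\log(1/\tau).
\]

Take $\tau=N^{-1/\alpha'}$. The ball $B_\varrho(\xi_i,\tau^{-1/M}r)$ has a $\tau r$-net with at most $C\tau^{-2n(1+1/M)}$ points, and this is at most $N$ for large $N$. Let $Y_i$ consist of those $F$ for which $e_F$ vanishes on the net. If $F\in Y_i$ and $\|F\|\le1$, then $|e_F|\le C\tau\log(1/\tau)$ on the ball. Outside the ball, $|p|^{1/2}\le C\tau$. Thus
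\[
|pe_F|\le C\tau\log(1/\tau)\,|p|^{1/2}\quad\text{on }\partial D.
\]
Since $\alpha'<\alpha$, this gives (iii). None of the constants depends on $r$.
\end{proof}

In one variable no regularity of the boundary is needed. For compact $K\subset\bC$, let $\mathrm R(K)$ be the closure in $\rC(K)$ of the rational functions with poles off $K$. Let $\rA(K)$ consist of the functions in $\rC(K)$ that are holomorphic on the interior of $K$.

\begin{proposition}\label{P:plane}
The algebras $\mathrm R(K)$ and $\rA(K)$ are $\frac83$-localizable.
\end{proposition}

\begin{proof}
Let $Y$ be either algebra. By Borsuk's theorem, we may extend the functions in $Y$ to bounded continuous functions on $\bC$, linearly and isometrically. Take a smooth partition of unity $\{\chi_i\}$ with $|\ol\partial\chi_i|\le C/r$, subordinate to the discs of radius $r$ about the points $c_i$ of a square grid of mesh $r$. Keep those $\chi_i$ whose support meets $K$, say at $\xi_i$. Put $h_i(x)=C(1+|x-c_i|/r)^{-3}$. Then (i) and (ii) hold for small $r$.

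Fix $i$. Vitushkin's localization operator preserves $Y$ \cite[Chapters II and VIII]{Gamelin}. That is, for $F\in Y$ the function $\chi_iF+e_F$ lies in $Y$, where
\[
e_F(x)=\frac1\pi\int\frac{F(w)\ol\partial\chi_i(w)}{w-x}\,dA(w).
\]
The Cauchy transform of a bounded function supported in the unit disc is H\"older of every order less than one. After scaling, this gives
\[
|e_F(x)-e_F(x')|\le C\|F\|(|x-x'|/r)^{3/4}.
\]
Let $Y_i$ be defined by requiring $e_F$ to vanish to third order at infinity, which is two conditions, and at the $N-2$ points of a $CN^{-1/2}r$-net of the disc $|x-c_i|\le2r$. For $F\in Y_i$ we get $|e_F|\le CN^{-3/8}\|F\|$ on this disc. The maximum principle for $(x-c_i)^3e_F(x)$ gives the required decay outside it.
\end{proof}

\section{Subspaces of finite codimension}\label{S:codim}

Let $D\subset\bC^m$ be strictly pseudoconvex with $m\ge2$, and use the chart from Subsection \ref{SS:H}. We show that a subspace of finite codimension contains a function bounded below on any given ball, provided that the ball stays away from a fixed finite set.

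\begin{proposition}\label{P:pierce}
Fix $M>2m$. There are constants $C_1\ge4$ and $c_1>0$ with the following property. Let $E\subset\rA(D)$ be a subspace of codimension at most $N$, where $N\ge1$, and put $\Lambda=C_1N^{1/2M}$. Then there is a non-empty set $Z\subset\bH$ with at most $N+1$ points such that if $B=B(y,r)$ meets $\ol{B(0,1)}$ and $\dist(y,Z)\ge\Lambda r$, then
\begin{enumerate}[label=\normalfont{(\roman*)}]
\item $B\subset B(0,2)$, and
\item there is $f\in E$ with $\|f\|\le2$ and $|f|\ge c_1$ on $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $L=\Lambda/4$ and write $LB=B(y,Lr)$. We consider only balls with $LB\subset B(0,2)$. By \eqref{e:peak}, there is $c_1\in(0,1/2]$ such that $|p_{y,r}|\ge2c_1$ on $B$. Also $|p_{y,r}|\le CL^{-2M}$ on $\partial D\setminus LB$, and we choose $C_1$ so large that this is at most $c_1/N$. Call $B$ \emph{bad} if (ii) fails.

We claim that there do not exist $N+1$ bad balls $B_i=B(y_i,r_i)$ for which the sets $LB_i$ are disjoint. Otherwise, the bound on the codimension provides scalars $a_i$ with $\max_i|a_i|=1$ such that
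\[
f=\sum_{i=0}^Na_ip_{y_i,r_i}\in E .
\]
At each point of $\partial D$, all terms but one are at most $c_1/N$ in modulus, so $\|f\|\le2$. If $|a_j|=1$, then $|f|\ge2c_1-c_1$ on $B_j$. Thus $B_j$ is not bad, and the claim follows.

Fix $s>0$, and select bad balls $B_1,B_2,\dots$ of radius at least $s$ as in Vitali's lemma, but favouring small balls. At each stage, consider the bad balls $B$ of radius at least $s$ for which $LB$ misses all the previous $LB_i$. Select one whose radius is at most twice the infimum of their radii. By the claim, the process stops after at most $N$ steps. Let $Z_s$ be the set of centres selected.

If $B=B(y,r)$ is bad and $r\ge s$, then $LB$ meets some $LB_i$. For the first such $i$ we have $r_i\le2r$, and hence $\dist(y,Z_s)\le3Lr$. Now let $s\to0$ along a sequence for which the at most $N$ points of $Z_s$ converge. Let $Z$ consist of their limits together with $0$. Then $\dist(y,Z)\le3Lr$ for every bad ball $B(y,r)$.

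Finally, suppose that $B=B(y,r)$ meets $\ol{B(0,1)}$ and $\dist(y,Z)\ge4Lr$. Then $4Lr\le|y|<1+Lr$, so $Lr<1/3$ and $LB\subset B(0,2)$. This gives (i). The ball is not bad by the previous paragraph, which gives (ii).
\end{proof}

\section{A Hardy inequality}\label{S:hardy}

In this section we work on $\bH$, and constants depend only on $m$. Let $Z\subset\bH$ be a non-empty set with at most $N$ points, and write $\Delta(y)=\dist(y,Z)$. Off $Z$, the function $\Delta$ is locally Lipschitz in the Euclidean sense and $|\nabla\Delta|\le C$. The dependence on $N$ in the next inequality is what matters to us. The proof uses Maz'ya's truncation method.

\begin{lemma}\label{L:hardy}
If $u\ge0$ is integrable on $\bH$ and locally Lipschitz off $Z$, then
\[
\int u\le CN^{1/(Q-1)}\int\Delta\,|\nabla u| .
\]
\end{lemma}

\begin{proof}
We may assume that the right side is finite. For $j\in\mathbb Z$, let $u_j=\min\{(u-2^j)_+,2^j\}/2^j$, and let $a_j$ be the measure of $\{u>2^{j+1}\}$. If $a_j>0$, put
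\[
r=\gamma\, a_j^{1/Q}N^{-1/(Q-1)},\qquad\vartheta=\min\{1,(\Delta/r-1)_+\},
\]
where $\gamma>0$ is a small constant. The set $\{\vartheta<1\}$ has measure at most $CNr^Q\le C\gamma^Qa_j\le a_j/2$. Hence $\vartheta u_j=1$ on a set of measure at least $a_j/2$. Moreover $\vartheta\le\Delta/r$, and
\[
\int|\nabla\vartheta|\le CNr^{Q-1}=C\gamma^{Q-1}a_j^{(Q-1)/Q}.
\]
Theorem \ref{T:sob} applied to $\vartheta u_j$ gives
\[
(a_j/2)^{(Q-1)/Q}\le\frac Cr\int\Delta|\nabla u_j|+C\gamma^{Q-1}a_j^{(Q-1)/Q}.
\]
For small $\gamma$ the last term can be absorbed on the left. Therefore
\[
2^ja_j\le CN^{1/(Q-1)}\int_{\{2^j<u<2^{j+1}\}}\Delta|\nabla u| .
\]
Sum over $j$ and use $\int u\le\sum_j2^{j+1}a_j$.
\end{proof}

We also require a standard fact.

\begin{lemma}\label{L:div}
Every real $w\in\rC_c^\infty(B(0,1))$ with integral zero can be written as $\sum_kX_k\psi_k$ with real $\psi_k\in\rC_c^\infty(B(0,1))$.
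\end{lemma}

\begin{proof}
Since $B(0,1)$ is connected, $w$ is the Euclidean divergence of a smooth field with compact support in $B(0,1)$. Each term $\partial_{s_k}\phi$ equals $X_k\phi+\partial_t(\ell_k\phi)$ for a linear function $\ell_k$ of $s$. Finally, $4\partial_t\phi=X_m(X_1\phi)-X_1(X_m\phi)$.
\end{proof}

We can now estimate a measure in terms of its failure to be constant away from $Z$.

\begin{theorem}\label{T:rigid}
Let $\omega$ and $\E$ be finite positive measures on $\bH$ with $\omega(Z)=0$, and let $\Lambda\ge4$. Suppose that
\begin{equation}\label{e:hyp}
\Big|\int X_k\psi\,d\omega\Big|\le\|\nabla\psi\|_\infty\,\E(B)
\end{equation}
for every $k$, every ball $B=B(y,r)$ with $\Delta(y)\ge\Lambda r$, and every real $\psi\in\rC_c^\infty(B)$. Then
\[
\|\omega\|\le C\Lambda N^{1/(Q-1)}\|\E\| .
\]
\end{theorem}

\begin{proof}
For a function $w$ on $\bH$, write $w_{y,r}(\zeta)=w(\delta_{1/r}(y^{-1}\zeta))$. Then $X_k(r\psi_{y,r})=(X_k\psi)_{y,r}$. By Lemma \ref{L:div} and \eqref{e:hyp}, each real $w\in\rC_c^\infty(B(0,1))$ with integral zero satisfies
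\begin{equation}\label{e:w}
\Big|\int w_{y,r}\,d\omega\Big|\le C_w\,\E(B(y,r))\quad\text{whenever }\Delta(y)\ge\Lambda r .
\end{equation}

Fix $v\in\rC_c^\infty(B(0,1))$ with $0\le v\le1$ and $v=1$ on $B(0,1/2)$, and let
\[
U(y,r)=r^{-Q}\int v_{y,r}\,d\omega .
\]
Let $\tilde X_k$ be the right invariant field that agrees with $X_k$ at $0$, and let $\Theta$ be the generator of the dilations. Differentiating in $y$ and in $r$ gives
\[
X_kU=-r^{-Q-1}\int(\tilde X_kv)_{y,r}\,d\omega,\qquad
\partial_rU=-r^{-Q-1}\int(Qv+\Theta v)_{y,r}\,d\omega .
\]
The functions $\tilde X_kv$ and $Qv+\Theta v$ have integral zero, so \eqref{e:w} applies to them. For $y\notin Z$, put $r(y)=\Delta(y)/\Lambda$ and $u(y)=U(y,r(y))$. Then $u$ is locally Lipschitz off $Z$, and the chain rule gives
\begin{equation}\label{e:grad}
\Delta(y)|\nabla u(y)|\le C\Lambda\,r(y)^{-Q}\,\E(B(y,r(y)))\quad\text{a.e.}
\end{equation}

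The function $r(\cdot)$ is $\frac14$-Lipschitz for the gauge metric. Thus $\zeta\in B(y,r(y))$ implies that $r(y)\asymp r(\zeta)$. By Fubini's theorem, every finite positive measure $\tau$ satisfies
\[
\int r(y)^{-Q}\,\tau(B(y,r(y)))\,dy\le C\|\tau\| .
\]
Taking $\tau=\omega$ shows that $u$ is integrable. Taking $\tau=\E$ and using \eqref{e:grad} shows that $\int\Delta|\nabla u|\le C\Lambda\|\E\|$.

On the other hand, if $\zeta\notin Z$ and $y\in B(\zeta,r(\zeta)/4)$, then $r(y)\asymp r(\zeta)$ and $v_{y,r(y)}(\zeta)=1$. Hence $\int u\ge c\,\omega(\bH\setminus Z)=c\|\omega\|$. Now apply Lemma \ref{L:hardy}.
\end{proof}

\section{The dimension conjecture}\label{S:main}

Let $D\subset\bC^m$ be strictly pseudoconvex with $m\ge2$. Let $K$ be a compact metric space, and let $Y\subset\rC(K)$ be a closed subspace. Suppose that $\rA(D)$ is isomorphic to a complemented subspace of $Y$. Then there are bounded linear maps
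\[
J:\rA(D)\to Y,\qquad P:Y\to\rA(D),\qquad PJ=I .
\]
Our first task is to extract from $J$ and $P$ a map from $K$ to $\partial D$.

By the Hahn--Banach theorem, restriction maps the unit ball of $\rC(K)^*$ onto that of $Y^*$. Both balls are weak-$*$ compact and metrizable, and the same is true with $\rA(D)\subset\rC(\partial D)$ in place of $Y\subset\rC(K)$. By Subsection \ref{SS:sel}, there are Borel families of measures $\mu_\zeta$ on $K$ and $\nu_x$ on $\partial D$ such that
\[
(PF)(\zeta)=\int F\,d\mu_\zeta,\qquad(Jf)(x)=\int f\,d\nu_x,
\]
with $\|\mu_\zeta\|\le\|P\|$ and $\|\nu_x\|\le\|J\|$. Let $\lambda$ be Lebesgue measure on the ball $B(0,2)$ of our chart. Define a complex measure $\Pi$ on $B(0,2)\times K\times\partial D$, and a finite positive measure $\Sigma$ on $B(0,2)\times K$, by
\[
d\Pi(\zeta,x,\eta)=d\nu_x(\eta)\,d\mu_\zeta(x)\,d\lambda(\zeta),\qquad
d\Sigma(\zeta,x)=d|\mu_\zeta|(x)\,d\lambda(\zeta).
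\]

\begin{lemma}\label{L:graph}
There is a continuous map $\phi:K\to\ol{B(0,1)}$ such that the set
\[
\Gamma=\{(\phi(x),x,\phi(x)):x\in K\}
\]
has positive $|\Pi|$-measure.
\end{lemma}

\begin{proof}
As $r\to0$, the functions $p_{\zeta,r}$ converge boundedly to the indicator function of $\{\zeta\}$. In particular, $\nu_x(\{\zeta\})$ is a Borel function of $(x,\zeta)$. Since $(PJp_{\zeta,r})(\zeta)=1$, we obtain
\[
\int\nu_x(\{\zeta\})\,d\mu_\zeta(x)=1\quad\text{for every }\zeta .
\]
Integrating over $\zeta\in B(0,1)$ shows that $\Pi$ gives non-zero mass to
\[
\{(\zeta,x,\zeta):\zeta\in B(0,1),\ \nu_x(\{\zeta\})\ne0\}.
\]
Each $\nu_x$ has only countably many atoms. By the Lusin--Novikov theorem, this set is a countable union of sets of the form $\{(\phi_l(x),x,\phi_l(x)):x\in K_l\}$ with $K_l$ and $\phi_l$ Borel. One of them has positive $|\Pi|$-measure. By Lusin's theorem we may shrink $K_l$ so that it is compact and $\phi_l$ is continuous on it. Since $\ol{B(0,1)}$ is compact and convex, Tietze's theorem provides the required extension $\phi$.
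\end{proof}

The restriction of $\Pi$ to $\Gamma$ is the image of a measure $\theta\beta$ under the map $x\mapsto(\phi(x),x,\phi(x))$. Here $\beta$ is a non-zero positive measure on $K$, and $\theta$ is a Borel function with $|\theta|=1$. The first marginal of $|\Pi|$ is absolutely continuous with respect to $\lambda$, so the image measure $\phi_*\beta$ has no atoms.

We now come to the central result of the paper.

\begin{theorem}\label{T:main}
Let $D\subset\bC^m$ be strictly pseudoconvex with $m\ge2$, and let $Y$ be $\alpha$-localizable for some $\alpha<2m-1$. Then $\rA(D)$ is not isomorphic to a complemented subspace of $Y$.
\end{theorem}

\begin{proof}
Suppose otherwise, and keep the notation above. Choose $M>2m$ so that
\begin{equation}\label{e:exp}
\gamma:=\frac1{2M}+\frac1{2m-1}<\frac1\alpha .
\end{equation}
Fix $N\ge N_0$, numbers $\rho,\ep>0$, and $\theta_0\in\rC(K)$ with $|\theta_0|\le1$. The constants below do not depend on these four choices. Let $\xi_i$, $\chi_i$, $h_i$ and $Y_i$ be as in Definition \ref{D:loc}, and put
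\[
p_i=p_{\phi(\xi_i),\rho},\qquad
E_i=\{f\in\rA(D):J(p_if)\in Y_i\},\qquad
\omega_i=\phi_*(\chi_i\beta).
\]
The positive measure $\omega_i$ has no atoms and is supported in $\ol{B(0,1)}$. The subspace $E_i$ has codimension at most $N$. Let $Z_i$ and $\Lambda=C_1N^{1/2M}$ be given by Proposition \ref{P:pierce} applied to $E_i$.

We verify \eqref{e:hyp} for $\omega_i$. Let $B=B(y,r)$ satisfy $\dist(y,Z_i)\ge\Lambda r$, and let $\psi\in\rC_c^\infty(B)$ be real with $\|\nabla\psi\|_\infty\le1$. If $B$ misses $\ol{B(0,1)}$, there is nothing to prove. Otherwise $B\subset B(0,2)$, and there is $f\in E_i$ with $\|f\|\le2$ and $|f|\ge c_1$ on $B$. Put
\[
g=\frac{p_i}{f}\,\mathcal D_k\psi,\qquad F=J(p_if)\in Y_i .
\]
By \eqref{e:D}, we have $|g|\le C|p_i|\mathbf 1_B$. By \eqref{e:ann}, the measure $g\lambda$ annihilates $\rA(D)$. We estimate the integral
\[
S=\int g(\zeta)\chi_i(x)p_i(\eta)f(\eta)\,d\Pi
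=\int g(\zeta)\Big(\int\chi_iF\,d\mu_\zeta\Big)d\lambda(\zeta)
\]
in two ways.

First, choose $F'\in Y$ as in Definition \ref{D:loc}(iii). Since $PF'\in\rA(D)$, we have $\int g\,PF'\,d\lambda=0$. So we may replace $\chi_iF$ by $\chi_iF-F'$ in the last integral, and therefore
\begin{equation}\label{e:one}
|S|\le CN^{-1/\alpha}\int\mathbf 1_B(\zeta)\,h_i(x)\,d\Sigma .
\end{equation}

Second, on $\Gamma$ we have $\zeta=\eta$, so the function $f$ cancels. The contribution of $\Gamma$ to $S$ is
\[
S_\Gamma=\int(\mathcal D_k\psi)(\phi(x))\,p_i(\phi(x))^2\,\theta(x)\chi_i(x)\,d\beta(x),
\]
and
\begin{equation}\label{e:two}
|S-S_\Gamma|\le C\int_{\Gamma^c}\mathbf 1_B(\zeta)\,|p_i(\zeta)p_i(\eta)|\,\chi_i(x)\,d|\Pi| .
\end{equation}
If we put $q_i(x)=|1-\ol{\theta_0(\xi_i)}\,\theta(x)\,p_i(\phi(x))^2|$, then
\begin{equation}\label{e:three}
\Big|\int\mathcal D_k\psi\,d\omega_i-\ol{\theta_0(\xi_i)}\,S_\Gamma\Big|
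\le C\int\mathbf 1_B(\phi(x))\,q_i(x)\chi_i(x)\,d\beta(x).
\end{equation}

As a function of the set $B$, the sum of the right sides of \eqref{e:one}, \eqref{e:two} and \eqref{e:three} is a finite positive measure $\E_i$ on $\bH$. It does not depend on $\psi$, $k$ or $f$. Since $\omega_i$ is real and $\re\mathcal D_k\psi=X_k\psi$, the three estimates give
\[
\Big|\int X_k\psi\,d\omega_i\Big|\le\E_i(B),
\]
which is \eqref{e:hyp}. By Theorem \ref{T:rigid}, $\|\omega_i\|\le CN^\gamma\|\E_i\|$. Summing over $i$ and using Definition \ref{D:loc}(i), we find that
\begin{multline*}
\|\beta\|\le CN^\gamma\Big(N^{-1/\alpha}
+\int_{\Gamma^c}\sum_i\chi_i(x)|p_i(\zeta)p_i(\eta)|\,d|\Pi|\\
+\int\sum_i\chi_i(x)q_i(x)\,d\beta(x)\Big).
\end{multline*}

It remains to pass to the limit, with $N$ fixed. The functions $\theta_0(\xi)$ and $p_{\phi(\xi),\rho}(\zeta)$ are uniformly continuous in $(\xi,\zeta)$. By Definition \ref{D:loc}(i) and (ii), replacing $\xi_i$ by $x$ in $p_i$ and $q_i$ changes the two integrands by an amount that tends to $0$ uniformly as $\ep\to0$. Since $p_{\phi(x),\rho}(\phi(x))=1$, we get
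\[
\|\beta\|\le CN^\gamma\Big(N^{-1/\alpha}
+\int_{\Gamma^c}|p_{\phi(x),\rho}(\zeta)p_{\phi(x),\rho}(\eta)|\,d|\Pi|
+\int|1-\ol{\theta_0}\theta|\,d\beta\Big).
\]
As $\rho\to0$, the first integrand tends boundedly to $0$ at every point outside $\Gamma$. The second integral tends to $0$ as $\theta_0\to\theta$ in $L^1(\beta)$. Therefore
\[
\|\beta\|\le CN^{\gamma-1/\alpha}\quad\text{for all }N\ge N_0 .
\]
By \eqref{e:exp} this forces $\beta=0$, which contradicts Lemma \ref{L:graph}.
\end{proof}

\begin{corollary}\label{C:main}
Let $D\subset\bC^m$ be strictly pseudoconvex with $m\ge2$. Then $\rA(D)$ is not isomorphic to a complemented subspace of
\begin{enumerate}[label=\normalfont{(\roman*)}]
\item $\rA(D')$, for any strictly pseudoconvex $D'\subset\bC^n$ with $n<m$, or
\item $\mathrm R(K)$ or $\rA(K)$, for any compact $K\subset\bC$.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $8/3<3\le2m-1$, part (ii) follows from Proposition \ref{P:plane} and Theorem \ref{T:main}. This includes the case $n=1$ of (i). If $2\le n<m$, use Theorem \ref{T:local} with $\alpha=2n+\frac12<2m-1$.
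\end{proof}

\begin{corollary}\label{C:balls}
The algebra $\rA(\bB_m)$ is isomorphic to a complemented subspace of $\rA(\bB_n)$ if and only if $m\le n$. In particular, the ball algebras are pairwise non-isomorphic.
\end{corollary}

\begin{proof}
Necessity is Corollary \ref{C:main}. If $m\le n$, then setting the last $n-m$ variables equal to $0$ projects $\rA(\bB_n)$ onto a copy of $\rA(\bB_m)$.
\end{proof}

Together with the theorems of Henkin \cite{Henkin} and Bourgain \cite{Bdim}, this shows that no two of the spaces $\rA(\bB_d)$, $d\ge1$, and $\rA(\bD^d)$, $d\ge2$, are isomorphic. The word ``complemented'' cannot be omitted, since the disc algebra contains a copy of every separable Banach space \cite{Pel}.

We finish by returning to the algebra $\A_d$. Let $H^2_d$ be the Drury--Arveson space and $\M_d$ its multiplier algebra. The duals of $\A_d$ and $\rA(\bB_d)$ are described by parallel formulas, and yet the description itself shows that these spaces differ.

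\begin{proposition}\label{P:DA}
For $d\ge2$, the algebra $\A_d$ is not isomorphic to a complemented subspace of any ball algebra.
\end{proposition}

\begin{proof}
Ball algebras have the Dunford--Pettis property \cite{BDP}, and it passes to complemented subspaces. We show that $\A_d$ lacks it. Let $f_n$ be the monomial $(z_1z_2)^n$, normalized in $H^2_d$. Then $\|f_n\|_{\A_d}=1$ and $\|f_n\|_\infty\asymp n^{-1/4}$ \cite{Arv}. By \cite[Corollary 4.3 and Theorem 4.4]{CD}, every functional on $\A_d$ is the sum of a weak-$*$ continuous functional on $\M_d$ and a measure on the sphere. Hence $f_n\to0$ weakly in $\A_d$. The functionals $\Psi_n=\ip{\,\cdot\,,f_n}_{H^2_d}$ are the images of an orthonormal sequence under a bounded map, so they tend weakly to $0$ in $\A_d^*$. However, $\Psi_n(f_n)=1$ for all $n$.
\end{proof}

Our method does not decide whether $\A_m$ and $\A_n$ are isomorphic for $m>n\ge2$. The obstacle is that Definition \ref{D:loc} relies on the supremum norm, which is not comparable to the multiplier norm.

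\end{document}
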